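\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Rz}{\mathbb{R}}
\newcommand{\Ez}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ap}{\alpha_{\rm p}}
\newcommand{\al}{\alpha_{\rm e}}
\newcommand{\rp}{\rho_{\rm p}}
\newcommand{\re}{\rho_{\rm e}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[The optimal Evans--Krylov exponent]{The optimal Evans--Krylov exponent\\ up to polynomial factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the best H\"older exponent of the Hessian of solutions to convex fully nonlinear parabolic and elliptic equations, up to a factor polynomial in the dimension and the ellipticity ratio. It is the overlap of two Gaussian densities. Up to this factor, no solution of a convex parabolic equation is less regular than the self-similar solution of Caffarelli and Stefanelli.
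\end{abstract}

\maketitle

\section{Introduction}

When $F$ is convex and uniformly elliptic, solutions of
\begin{equation}\label{eq}
u_t=F(D^2u)\qquad\text{and of}\qquad F(D^2u)=0
\end{equation}
have H\"older continuous second derivatives \cite{Evans,Krylov82,Wang,CC}. This is the Evans--Krylov theorem. Our purpose is to find out how small its exponent really is. We normalize the ellipticity constants to be $1$ and $K>1$, so that
\begin{equation}\label{ell}
\tr M'\le F(M+M')-F(M)\le K\tr M'\qquad\text{for all } M'\ge0 .
\end{equation}
Let $Q_r=B_r\times(-r^2,0)\subset\Rz^{n+1}$. We denote by $\ap(n,K)$ the supremum of those $\alpha\in(0,1)$ such that, for every convex $F$ satisfying \eqref{ell}, every bounded viscosity solution of $u_t=F(D^2u)$ in $Q_1$ has $D^2u\in C^\alpha(Q_{1/2})$. H\"older spaces refer to the parabolic distance. The elliptic exponent $\al(n,K)$ is defined in the same way on balls.

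Upper bounds come from examples. {\sc Caffarelli \& Stefanelli} \cite{CS} built a radial self-similar solution of $u_t=\max\{\Delta u,\Delta u/2\}$ whose time derivative is not Lipschitz in time. {\sc Kriventsov \& Soria-Carro} \cite{KSC} showed that Lipschitz continuity in space also fails when the ratio of the diffusivities is large. In the elliptic case, the maximum of two linear operators has $C^{2,1}$ solutions in the plane \cite{CDS}, but {\sc Fern\'andez-Real} \cite{FR} recently proved that $\al(2,3)<1$ and that $\al(4,K)\to0$ as $K\to\infty$. He points out that the optimal exponent is not known even for finitely many operators.

The published lower bounds are far from these examples. Apart from the perturbative regime $K\approx1$ (see {\sc Kim \& Lee} \cite{KL}) and from low dimensions, they rest on the Krylov--Safonov weak Harnack inequality, whose constant is exponentially small in $K$. For linear equations in divergence form, {\sc Guerra} \cite{Guerra} has shown that an exponential loss does occur. For \eqref{eq} we prove the following.

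\begin{theorem}\label{main}
Let
$$\theta=\frac{\log K}{K-1},\qquad \rp=\theta e^{1-\theta},\qquad \re=\frac{2\sqrt K}{K+1}.$$
There is an absolute constant $C$ such that, for all $n\ge1$ and $K>1$,
\begin{enumerate}
\item[i)] $C^{-1}(nK)^{-5}\,\rp^{n/2}\le\ap(n,K)\le C(nK)^2\,\rp^{n/2}$,
\item[ii)] $C^{-1}(nK)^{-5}\,\re^{n/2}\le\al(n,K)\le C(nK)^2\,\re^{n/2}$,
\item[iii)] the two upper bounds are already forced, respectively, by the equations
\begin{gather}
u_t=\max\{\Delta u,K\Delta u\},\label{cs}\\
\max\{K\Delta'u+\Delta''u,\ \Delta'u+K\Delta''u\}=0,\label{fr}
\end{gather}
where $\Delta'$ acts on the first $\lfloor n/2\rfloor$ variables and $\Delta''$ on the others.
\end{enumerate}
\end{theorem}

The degree of the polynomial gap does not depend on $n$ or $K$. Hence the theorem identifies both the exact rate of decay in the dimension and, up to a bounded error, the power of $K$.

\begin{corollary}\label{cor}
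For every $K>1$,
$$\lim_{n\to\infty}\ap(n,K)^{2/n}=\rp,\qquad \lim_{n\to\infty}\al(n,K)^{2/n}=\re .$$
For every $n$, one has $\ap=K^{-n/2+O(1)}$ and $\al=K^{-n/4+O(1)}$ as $K\to\infty$, where $|O(1)|\le6$ for large $K$.
\end{corollary}

The lower bounds are special cases of a result for arbitrary Bellman equations. Let $\cA_K$ be the set of symmetric matrices with $I\le a\le KI$, and write $a:M=\tr(aM)$. Given a nonempty compact set $\cA\subset\cA_K$, let $\cF(\cA)$ be the class of convex $F$ which have a subgradient in $\cA$ at every point. Equivalently,
$$F(M)=\max_{a\in\cA}\,\big(a:M-F^*(a)\big),$$
where $F^*$ is the convex conjugate. The class $\cF(\cA_K)$ consists of all convex $F$ satisfying \eqref{ell}. We introduce the heat kernels at time one and their overlaps,
\begin{gather*}
\gamma_a(y)=\frac{e^{-a^{-1}y\cdot y/4}}{\sqrt{\det(4\pi a)}},\\
\Theta(a,b)=\int_{\Rz^n}\min\{\gamma_a,\gamma_b\},\qquad \Theta(\cA)=\min_{a,b\in\cA}\Theta(a,b).
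\end{gather*}

\begin{theorem}\label{bellman}
There is an absolute constant $c_0>0$ with the following property. Let $\cA\subset\cA_K$ be nonempty and compact, and let
\begin{equation}\label{alpha}
\alpha=\frac{c_0\,\Theta(\cA)}{n^3K^2\log^2(2K)} .
\end{equation}
If $F\in\cF(\cA)$ and $u$ is a bounded viscosity solution of $u_t=F(D^2u)$ in $Q_1$, then
$$[u_t]_{C^\alpha(Q_{1/2})}+[D^2u]_{C^\alpha(Q_{1/2})}\le C_{\cA}\big(\|u\|_{L^\infty(Q_1)}+|F(0)|\big),$$
where $C_\cA$ depends only on $n$, $K$, and $\cA$.
\end{theorem}

Thus, however many controls there are, the exponent is bounded below in terms of the worst pair. The reason is as follows. Along an optimally controlled diffusion the Hessian is a supermartingale, so at most scales it is not expected to drop. At a point where it is not expected to drop, we show that $u$ is close to its Taylor polynomial in $L^1(\gamma_a)$, where $a$ is the control in use at that point. Two such polynomials must then agree wherever the two Gaussians overlap. No Harnack inequality enters the exponent. The classical Evans--Krylov theorem is used only to start from classical solutions and to obtain compactness.

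Section \ref{gauss} collects the facts on Gaussian overlaps. Theorem \ref{bellman} is proved in Section \ref{proofB} and Theorem \ref{main} in Section \ref{proofM}.

Several ingredients are classical. That pure second derivatives are supersolutions is the basis of \cite{Evans,Krylov82}, and comparing an optimal path with its translates is a standard device in \cite{Krylov80}. That $u$ is a supersolution of each linear equation in the Bellman family is exploited in \cite{CC,CSi}. Our blow-up argument follows the scheme of {\sc Simon} \cite{Simon} and {\sc Serra} \cite{Serra}. The examples are those of \cite{CS} and \cite{FR}, carried out for general $n$ and $K$; we return to them in Subsection \ref{remarks}.

\section{Gaussian overlaps}\label{gauss}

Throughout, $C$ stands for absolute constants and
$$N=n\log(2K)\ge\log2 .$$
For a symmetric matrix, $|M|$ is the sum of the absolute values of the eigenvalues. Hence $|a:M|\le K|M|$ for $a\in\cA_K$, and $|M|=\tr M$ if $M\ge0$.

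Let $a,b\in\cA_K$, $m=\min\{\gamma_a,\gamma_b\}$, and $\Theta=\Theta(a,b)$. Since $m\ge K^{-n/2}\gamma_I$, we have
\begin{equation}\label{trivial}
\Theta\ge K^{-n/2}.
\end{equation}
Jensen's inequality for the probability density $m/\Theta\le\gamma_a/\Theta$ gives
$$\frac1{8\Theta}\int (a^{-1}y\cdot y)\,m\le\log\Big(\frac1\Theta\int e^{a^{-1}y\cdot y/8}\gamma_a\Big)=\log\frac{2^{n/2}}{\Theta}\le\frac N2 .$$
The same holds for $b$. As $|a^{-1}y|^2\le a^{-1}y\cdot y$, we obtain
\begin{equation}\label{moment}
\int\big(|a^{-1}y|^2+|b^{-1}y|^2\big)\,m\le8N\Theta .
\end{equation}

Our first lemma says that a quadratic polynomial cannot be small on the whole overlap unless its Hessian is small.

\begin{lemma}\label{quad}
Let $a,b\in\cA_K$ and $|x-x'|\le N^{-1/2}$. Every polynomial $P$ of degree at most two satisfies
$$|D^2P|\le\frac{CnN}{\Theta(a,b)}\int|P(y)|\min\{\gamma_a(y-x),\gamma_b(y-x')\}\,dy .$$
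\end{lemma}

\begin{proof}
We may take $x=0$. Let $\tilde m$ denote the minimum in the statement, and let $E=\{|a^{-1}y|^2+|b^{-1}y|^2\le16N\}$. By \eqref{moment}, $\int_Em\ge\Theta/2$. For $y\in E$ and $|h|\le2N^{-1/2}$,
$$\log\frac{\gamma_a(y)}{\gamma_a(y+h)}=\frac12a^{-1}y\cdot h+\frac14a^{-1}h\cdot h\le4+\frac1N\le6,$$
and likewise for $b$. Hence $m(y)\le e^6\tilde m(y+h)$ for $y\in E$ and $|h|\le N^{-1/2}$. Integrating the identity $D^2P\,h\cdot h=P(y+h)+P(y-h)-2P(y)$ against $m$ on $E$, we find
$$\frac\Theta2\,|D^2P\,h\cdot h|\le4e^6\int|P|\,\tilde m .$$
Now sum over an orthogonal basis of eigenvectors $h$ of length $N^{-1/2}$.
\end{proof}

In order to compute overlaps, we compare them with the coefficient of {\sc Chernoff} \cite{Chernoff},
$$\chi(a,b)=\min_{0\le s\le1}\int\gamma_a^s\gamma_b^{1-s}.$$

\begin{lemma}\label{chernoff}
For $a,b\in\cA_K$ one has $\Theta(a,b)\le\chi(a,b)\le2N\,\Theta(a,b)$.
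\end{lemma}

\begin{proof}
The first inequality is clear. For the second we may assume $\Theta<1$. The function $\min\{\gamma_a(y),e^\ell\gamma_b(y)\}$ is log-concave in $(y,\ell)$. Marginals of log-concave functions are log-concave \cite{Prekopa}, so its integral $\vartheta(\ell)$ with respect to $y$ is log-concave. Thus $\vartheta(\ell)\le\Theta e^{(1-s)\ell}$ for some $s\in\Rz$ and all $\ell$. Since $\vartheta(\ell)\to1$ as $\ell\to+\infty$ and $e^{-\ell}\vartheta(\ell)\to1$ as $\ell\to-\infty$, necessarily $0<s<1$. We also have $\vartheta(\ell)\le\min\{1,e^\ell\}$. By Fubini's theorem,
\begin{align*}
\frac{1}{s(1-s)}\int\gamma_a^s\gamma_b^{1-s}&=\int_\Rz\vartheta(\ell)e^{-(1-s)\ell}d\ell\\
&\le\int_\Rz\min\{\Theta,e^{-(1-s)\ell},e^{s\ell}\}\,d\ell=\frac{\Theta(1+\log(1/\Theta))}{s(1-s)} .
\end{align*}
We conclude by \eqref{trivial}.
\end{proof}

\begin{lemma}\label{worst}
Let $a,b\in\cA_K$. Then
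\begin{enumerate}
\item[i)] $\chi(a,b)\ge\rp^{n/2}=\chi(I,KI)$,
\item[ii)] $\chi(\hat a,\hat b)\ge\re^{n/2}$ whenever $\hat a$ and $\hat b$ are positive multiples of $a$ and $b$ with equal determinants.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=\log K$ and $\psi_s(\ell)=\log(se^\ell+1-s)$. If $e^{\ell_1},\dots,e^{\ell_n}$ are the eigenvalues of $a^{-1}b$, then $|\ell_i|\le L$, and simultaneous diagonalization gives
\begin{equation}\label{formula}
-2\log\int\gamma_a^s\gamma_b^{1-s}=\sum_{i=1}^n\big(\psi_s(\ell_i)-s\ell_i\big).
\end{equation}

i) The function $\psi_s(\ell)-s\ell$ is convex in $\ell$ and invariant under $(s,\ell)\mapsto(1-s,-\ell)$. Each term in \eqref{formula} is therefore at most $\max_s(\psi_s(L)-sL)$. This maximum is attained when $1+s(K-1)=1/\theta$, and it equals $-\log\rp$. For the pair $(I,KI)$ all the $\ell_i$ equal $L$, so equality holds.

ii) Passing to $\hat a,\hat b$ shifts all the $\ell_i$ by the same constant. They now add up to zero and lie in an interval $[p,q]\ni0$ of length $2L$. Let $0<s<1$. By convexity, $\frac1n\sum\psi_s(\ell_i)$ is at most the value at $0$ of the chord of $\psi_s$ over $[p,q]$. Since $\psi_s(0)=0$, this value is $\int_p^q\omega\,\psi_s''$, where $\omega$ is the tent function on $[p,q]$ with peak $|p|q/(2L)\le L/2$ at $0$. The set $\{\omega>h\}$ is an interval of length at most $2(L-2h)$. Moreover, $\psi_s''$ is a translate of $1/(4\cosh^2(\ell/2))$, so its integral over such an interval is at most $\tanh(L/2-h)$. Hence
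$$\frac1n\sum_{i=1}^n\psi_s(\ell_i)\le\int_0^{L/2}\tanh(L/2-h)\,dh=\log\cosh(L/2)=-\log\re ,$$
and the assertion follows from \eqref{formula}.
\end{proof}

\section{Proof of Theorem \ref{bellman}}\label{proofB}

Fix $\cA$, write $\Theta=\Theta(\cA)$, and let $\alpha=c_0\Theta/(nN^2K^2)$ be as in \eqref{alpha}. We take $c_0$ so small that $\alpha\le\min\{1/6,1/(nK)\}$. The symbol $\Gamma$ stands for any quantity of the form $e^{CN}$. It absorbs absolute constants, fixed powers of $n$, $K$, $N$, and $(2K)^n$, and, by \eqref{trivial}, fixed powers of $1/\Theta$. Neither $C$ nor $\Gamma$ depends on $c_0$.

For $z=(x,t)$ and $z'=(x',t')$ let $d(z,z')=|x-x'|+|t-t'|^{1/2}$. The core of the proof is an estimate for global solutions, which we state with time reversed.

\begin{proposition}\label{global}
Let $F\in\cF(\cA)$. Assume that $u$, $Du$, $u_t$, and $H=D^2u$ are continuous on $\Rz^n\times[0,\infty)$, that $u_t+F(H)=0$ there, and that
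\begin{equation}\label{growth}
|H(z)-H(z')|\le A\,(1+d(z,z'))^\alpha\qquad\text{for all }z,z'.
\end{equation}
If the absolute constant $c_0$ is small enough, then $|H(z)-H(z')|\le A/20$ for all $z,z'\in\overline B_1\times[0,1]$.
\end{proposition}

The hypotheses of the proposition are in force until Subsection \ref{blowup}. Note that $u$ and its derivatives above grow polynomially in $x$, locally uniformly in $t$, and that $|u_t(z)-u_t(z')|\le K|H(z)-H(z')|$.

\subsection{Optimal paths}
Choose a Borel map $z\mapsto a(z)\in\cA\cap\partial F(H(z))$. For $a\in\cA$ with $F^*(a)<\infty$, define
$$f_a=F^*(a)-u_t-a:H=F^*(a)+F(H)-a:H .$$
Then $f_a\ge0$ everywhere, and $f_{a(z)}(z)=0$.

An \emph{optimal path} from $z=(x_0,t_0)$ is a process $Z_t=(X_t,t)$, $t\ge t_0$, where $X$ is a weak solution of
$$dX_t=\sqrt{2a(Z_t)}\,dW_t,\qquad X_{t_0}=x_0 .$$
Since $a(\cdot)$ is bounded, Borel, and uniformly nondegenerate, such a solution exists \cite[Thm.~2.6.1]{Krylov80}. Conditionally on its past up to a fixed time $t$, it is almost surely an optimal path from $Z_t$ \cite[Thm.~6.1.3]{SV}. We do not need uniqueness. The martingale $X$ has moments of all orders, and $\Ez|X_t-x_0|^2\le2nK(t-t_0)$. As $\alpha\le1/(nK)$, it follows that
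\begin{equation}\label{spread}
\Ez\,(1+d(z,Z_t))^\alpha\le CT^{\alpha/2}\qquad\text{if } T\ge1\text{ and }t-t_0\le T.
\end{equation}

For a shift $\zeta=(y,s)$ with $s\ge-t_0$, It\^o's formula gives
\begin{equation}\label{ito}
u(z+\zeta)-u(z)=\Ez\big[u(Z_t+\zeta)-u(Z_t)\big]+\Ez\int_{t_0}^tf_{a(Z_\sigma)}(Z_\sigma+\zeta)\,d\sigma ,
\end{equation}
and shows that $u(Z_t+\zeta)-u(Z_t)$ is a supermartingale. We add the cases $\zeta=(\pm y,0)$ and let $y\to0$. We also take $\zeta=(0,\pm s)$ and let $s\to0$, first at positive times and then, by continuity, down to $t=0$. By dominated convergence,
\begin{equation}\label{mart}
H(Z_t)\ \text{is a matrix supermartingale and}\ u_t(Z_t)\ \text{is a martingale}.
\end{equation}
We call
$$\cD=\Delta u(z)-\Ez\,\Delta u(Z_{t_0+T})\ge0$$
the \emph{drop} of the path over the horizon $T$.

\subsection{A small drop implies flatness}
The next lemma is the main step. It is essential that the large constant $\Gamma$ multiplies only a negative power of $T$, and not the drop.

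\begin{lemma}\label{flat}
Let $T\ge8$, and let $\cD$ be the drop over the horizon $T$ of an optimal path from $z=(x_0,t_0)$. There is a polynomial $P$ of degree at most two such that $D^2P=H(z)$ and
$$\int|u(x,t_0+1)-P(x)|\,\gamma_{a(z)}(x-x_0)\,dx\le2K\cD+\Gamma AT^{-1/8}.$$
\end{lemma}

\begin{proof}
By translation we assume $z=(0,0)$. Let $\tau$ be uniformly distributed in $[0,T]$ and independent of the path, and set
$$\bar z=Z_\tau,\qquad\bar a=a(\bar z),\qquad\bar u=u(\bar z+\cdot),\qquad\bar f=f_{\bar a}(\bar z+\cdot).$$
Let $g_s=\gamma_{2KsI}$ be the heat kernel of $2K\Delta$. By direct computation,
\begin{equation}\label{kernel}
\gamma_{sa}+s^{1/2}|D\gamma_{sa}|+s|D^2\gamma_{sa}|\le\Gamma g_s\qquad\text{for all } a\in\cA_K,\ s>0 .
\end{equation}

\emph{Step 1: the control $\bar a$ is almost optimal around $\bar z$.} For $s>0$ let
\begin{align*}
\delta_s(z')&=\int\big[u(z'+(y,s))-u(z')\big]g_s(y)\,dy\\
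&=\int_0^s\!\!\int(u_t+2K\Delta u)(z'+(y,\sigma))\,g_\sigma(y)\,dy\,d\sigma .
\end{align*}
By \eqref{growth}, $|\delta_s(z)-\delta_s(z')|\le3KAs\,(1+d(z,z'))^\alpha$. We average \eqref{ito}, with $t=T$ and $\zeta=(y,s)$, against $g_s(y)\,dy$. Using \eqref{spread}, we get
\begin{equation}\label{regret}
\Ez\int\bar f(y,s)\,g_s(y)\,dy=\frac{\delta_s(z)-\Ez\,\delta_s(Z_T)}{T}\le\Gamma A\,s\,T^{\alpha/2-1}.
\end{equation}

\emph{Step 2: comparison with a linear equation.} Let $S=T^{1/3}\ge2$, and define
$$h(\cdot,s)=\gamma_{(S-s)\bar a}*\bar u(\cdot,S)-(S-s)F^*(\bar a)\qquad\text{for } 0\le s<S.$$
Then $h_s+\bar a:D^2h=F^*(\bar a)$, while $\bar u_s+\bar a:D^2\bar u=F^*(\bar a)-\bar f$, and the two functions agree at $s=S$. Duhamel's formula yields $\bar u\ge h$ and
\begin{align*}
(\bar u-h)(0,0)&=\int_0^S\!\!\int\bar f(y,s)\,\gamma_{s\bar a}(y)\,dy\,ds,\\
D^2(\bar u-h)(0,0)&=\lim_{\varepsilon\to0}\int_\varepsilon^S\!\!\int\bar f(y,s)\,D^2\gamma_{s\bar a}(y)\,dy\,ds .
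\end{align*}
The second identity is obtained by integrating $\frac{d}{ds}\big(\gamma_{s\bar a}*D^2\bar u(\cdot,s)\big)=-D^2\gamma_{s\bar a}*\bar f(\cdot,s)$ from $\varepsilon$ to $S$ and using the continuity of $H$. Moreover, $\bar f(0,0)=0$, so that $(\bar u-h)_s=-\bar a:D^2(\bar u-h)$ at $(0,0)$. Since $\bar f\ge0$, the bounds \eqref{kernel} and \eqref{regret} imply
\begin{equation}\label{jet}
\Ez\Big[|\bar u-h|+|(\bar u-h)_s|+|D^2(\bar u-h)|\Big](0,0)\le\Gamma AS^2T^{\alpha/2-1}\le\Gamma AT^{-1/4}.
\end{equation}

\emph{Step 3: the function $h$ is almost quadratic.} We have $D^2h(\cdot,s)=\gamma_{(S-s)\bar a}*D^2\bar u(\cdot,S)$. Differentiating the kernel and using \eqref{growth} and \eqref{kernel}, we see that the first derivatives of $D^2h$ in $y$ and in $s$ are bounded on $\Rz^n\times[0,1]$ by
$$\Gamma AS^{(\alpha-1)/2}\le\Gamma AT^{-1/8}.$$
We expand $h(\cdot,1)$ at $y=0$, and we expand $h(0,\cdot)$ at $s=0$ using $h_s=F^*(\bar a)-\bar a:D^2h$. This gives, for all $y$,
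\begin{equation}\label{taylor}
\begin{split}
h(y,1)\ge{}&h(0,0)+h_s(0,0)+Dh(0,1)\cdot y+\tfrac12D^2h(0,0)\,y\cdot y\\
&-\Gamma AT^{-1/8}(1+|y|^3).
\end{split}
\end{equation}

\emph{Step 4: conclusion.} By \eqref{ito} with $\zeta=(y,1)$, and since $\bar u\ge h$,
$$u(y,1)-u(0,0)\ge\Ez\big[\bar u(y,1)-\bar u(0,0)\big]\ge\Ez\big[h(y,1)-\bar u(0,0)\big].$$
By \eqref{mart}, we have $\Ez\,u_t(\bar z)=u_t(0,0)$, and the matrix $B=H(0,0)-\Ez H(\bar z)$ satisfies $B\ge0$ and $\tr B\le\cD$. Let
$$P(y)=u(0,0)+u_t(0,0)+\Ez[Dh(0,1)]\cdot y+\tfrac12H(0,0)\,y\cdot y .$$
Then \eqref{jet} and \eqref{taylor} give
$$P(y)-u(y,1)\le\tfrac12By\cdot y+\Gamma AT^{-1/8}(1+|y|^3).$$
Write $a=a(0,0)$. As $\gamma_a$ has covariance $2a$ and $a:B\le K\cD$, we deduce that
$$\int\big(P-u(\cdot,1)\big)^+\gamma_a\le K\cD+\Gamma AT^{-1/8}.$$
On the other hand, $f_a\ge0$ and $f_a(0,0)=0$, whence
$$\int u(\cdot,1)\,\gamma_a\le u(0,0)+F^*(a)=u(0,0)+u_t(0,0)+a:H(0,0)=\int P\,\gamma_a .$$
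Therefore $\int|u(\cdot,1)-P|\,\gamma_a\le2\int(P-u(\cdot,1))^+\gamma_a$, and the lemma is proved.
\end{proof}

\subsection{Comparing two points}

\begin{lemma}\label{two}
Let $r\ge1$, $T\ge8$, $z=(x,t)$, and $z'=(x',t)$, with $|x-x'|\le rN^{-1/2}$. Let $\cD$ and $\cD'$ be the drops over the horizon $r^2T$ of optimal paths from $z$ and $z'$. Then
$$|H(z)-H(z')|\le\frac{CnNK}{\Theta}(\cD+\cD')+\Gamma Ar^\alpha T^{-1/8}.$$
\end{lemma}

\begin{proof}
The function $r^{-2}u(rx,r^2t)$ solves the same equation and satisfies \eqref{growth} with $Ar^\alpha$ in place of $A$. Hence we may assume $r=1$. Let $P$ and $P'$ be given by Lemma \ref{flat}, and apply Lemma \ref{quad} to $P-P'$ with the matrices $a(z)$ and $a(z')$. It remains to use $|P-P'|\le|u(\cdot,t+1)-P|+|u(\cdot,t+1)-P'|$.
\end{proof}

\subsection{Proof of Proposition \ref{global}}
Let $Z_t=(X_t,t)$ and $Z'_t=(X'_t,t)$ be independent optimal paths from $z,z'\in\overline B_1\times[0,1]$. For $t\ge1$ set
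\begin{align*}
\Omega(t)&=\Ez\,|H(Z_t)-H(Z'_t)|,\\
G(t)&=\Delta u(z)+\Delta u(z')-\Ez\big[\Delta u(Z_t)+\Delta u(Z'_t)\big].
\end{align*}
By \eqref{mart}, \eqref{growth}, and \eqref{spread}, the function $G$ is nondecreasing and
\begin{equation}\label{G}
0\le G(t)\le CAt^{\alpha/2}.
\end{equation}

We first claim that
\begin{equation}\label{back}
|H(z)-H(z')|\le5K\,\Omega(t)\qquad\text{for all } t\ge1.
\end{equation}
Let $M=\Ez H(Z_t)$ and $M'=\Ez H(Z'_t)$. By independence and Jensen's inequality, both $|M-M'|$ and $\Ez|H(Z_t)-M'|$ are at most $\Omega(t)$. By \eqref{mart} we have $H(z)\ge M$, and $F(H(Z_t))=-u_t(Z_t)$ is a martingale. Using \eqref{ell}, we obtain
\begin{align*}
|H(z)-M|&\le F(H(z))-F(M)=\Ez\big[F(H(Z_t))-F(M)\big]\\
&\le K\,\Ez|H(Z_t)-M|\le2K\,\Omega(t).
\end{align*}
The same holds for $|H(z')-M'|$, and \eqref{back} follows.

Next we estimate $\Omega(t)$. Let $T\ge8$, $r^2=tT$, and $\xi=|X_t-X'_t|/r$. Then $\Ez\,\xi^2\le(4+4nKt)/(tT)\le8nK/T$. On the event $\{\xi>N^{-1/2}\}$, condition \eqref{growth} gives
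$$|H(Z_t)-H(Z'_t)|\le Ar^\alpha(1+\xi)\le CNAr^\alpha\xi^2 .$$
On the complementary event we condition on the past up to time $t$ and apply Lemma \ref{two} at the points $Z_t$ and $Z'_t$. The two drops are nonnegative, and their sum has expectation $G(t+tT^2)-G(t)$. Altogether,
\begin{equation}\label{Omega}
\Omega(t)\le\frac{CnNK}{\Theta}\big(G(2T^2t)-G(t)\big)+\Gamma A(tT)^{\alpha/2}T^{-1/8}.
\end{equation}

Finally we select a good scale. Assume that $\alpha\log(2T^2)\le1$, and let $J\ge1$ be the integer part of $1/(\alpha\log(2T^2))$. Set $t_j=(2T^2)^j$, so that $t_J^\alpha\le e$. By \eqref{G}, $G(t_J)\le CA$. Hence there is $j\in\{0,\dots,J-1\}$ with
$$G(t_{j+1})-G(t_j)\le\frac{CA}{J}\le CA\,\alpha\log T .$$
We take $t=t_j$ in \eqref{back} and \eqref{Omega}. Since $t_jT\le t_J$, this gives
$$|H(z)-H(z')|\le A\Big(\frac{CnNK^2}{\Theta}\,\alpha\log T+\Gamma T^{-1/8}\Big)=A\Big(Cc_0\frac{\log T}{N}+\Gamma T^{-1/8}\Big).$$
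Choose $T=e^{C_1N}$, with an absolute constant $C_1$ so large that $T\ge8$ and $\Gamma T^{-1/8}\le1/40$. Then choose $c_0$ so small that $Cc_0C_1\le1/40$ and $\alpha\log(2T^2)\le1$. Both choices are independent of $n$, $K$, and $\cA$. This proves the proposition. \qed

\subsection{Blow-up}\label{blowup}
We now deduce Theorem \ref{bellman}. We use the classical Evans--Krylov theorem in the following form \cite{Krylov82,Wang}. There is $\alpha_0(n,K)>0$ such that, if $F\in\cF(\cA_K)$, bounded viscosity solutions of $u_t=F(D^2u)$ in $Q_1$ are classical and satisfy
\begin{equation}\label{EK}
\|u\|_{C^{2,\alpha_0}(Q_{3/4})}\le C(n,K)\big(\|u\|_{L^\infty(Q_1)}+|F(0)|\big).
\end{equation}
The parabolic norm here includes the $C^{\alpha_0}$ norms of $u_t$ and $D^2u$.

Because $F$ is Lipschitz, it suffices to estimate $D^2u$. Suppose that the estimate fails. Then there are $F_k\in\cF(\cA)$ and solutions $u_k$, with $\|u_k\|_{L^\infty(Q_1)}+|F_k(0)|\le1$, whose Hessians $H_k$ have $C^\alpha(Q_{1/2})$ seminorms which are infinite or tend to infinity. Let $\delta(z)$ be the distance from $z\in Q_{3/4}$ to the parabolic boundary of $Q_{3/4}$, and set
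$$q_k(z,z')=\min\{\delta(z),\delta(z')\}^\alpha\,\frac{|H_k(z)-H_k(z')|}{d(z,z')^\alpha}.$$
By \eqref{EK}, the $H_k$ are uniformly bounded in $Q_{3/4}$. We can therefore choose $r_k>0$ such that the numbers $m_k=\sup\{q_k(z,z'):d(z,z')\ge r_k\}$ are finite and tend to infinity. Pick $z_k=(x_k,t_k)$ and $z_k'$ with $d_k=d(z_k,z'_k)\ge r_k$ and $q_k(z_k,z'_k)\ge m_k/2$, labeled so that $z_k$ has the later time. Let
$$A_k=|H_k(z_k)-H_k(z'_k)|,\qquad\delta_k=\min\{\delta(z_k),\delta(z'_k)\}.$$
Since $A_k$ is bounded, $\delta_k/d_k\to\infty$. If $z,z'\in Q_{3/4}$ lie within distance $\delta_k/2$ of $z_k$ and $d(z,z')\ge d_k$, then
\begin{equation}\label{large}
|H_k(z)-H_k(z')|\le m_k\Big(\frac{2d(z,z')}{\delta_k}\Big)^\alpha\le4A_k\Big(\frac{d(z,z')}{d_k}\Big)^\alpha .
\end{equation}

Let $v_k$ be the function $u_k(x_k+d_kx,t_k-d_k^2t)/(A_kd_k^2)$ minus its second order parabolic Taylor polynomial at $(0,0)$. Its domain eventually contains any compact subset of $\Rz^n\times[0,\infty)$, and $\partial_tv_k+\tilde F_k(D^2v_k)=0$, where
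$$\tilde F_k(M)=\frac{F_k(H_k(z_k)+A_kM)-F_k(H_k(z_k))}{A_k}$$
belongs to $\cF(\cA)$. By \eqref{large}, on each compact set and for large $k$, the Hessian of $v_k$ satisfies \eqref{growth} with $A=12$. Indeed, two points $z,z'$ at distance less than one can both be compared with $z+(2e_1,0)$.

It follows that $D^2v_k$, $\partial_tv_k$, and $v_k$ are locally uniformly bounded. By \eqref{EK}, a subsequence converges locally uniformly, together with $Dv_k$, $D^2v_k$, and $\partial_tv_k$. We may also assume that $\tilde F_k$ converges locally uniformly, and its limit lies in $\cF(\cA)$ because $\cA$ is compact. The limit $v$ satisfies the hypotheses of Proposition \ref{global} with $A=12$. However, $|D^2v(0,0)-D^2v(z')|=1$ for some $z'\in\overline B_1\times[0,1]$, while the proposition bounds this quantity by $12/20$. This contradiction proves Theorem \ref{bellman}. \qed

\section{Proof of Theorem \ref{main}}\label{proofM}

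\subsection{The lower bounds}
Lemmas \ref{chernoff} and \ref{worst}.i give $\Theta(\cA_K)\ge\rp^{n/2}/(2N)$. By Theorem \ref{bellman},
\begin{equation}\label{lowp}
\ap(n,K)\ge\frac{\rp^{n/2}}{Cn^4K^2\log^3(2K)} .
\end{equation}

In the elliptic case we are free to multiply each linear operator by a positive number. Given $F\in\cF(\cA_K)$, let $\lambda(a)=K(\det a)^{-1/n}\in[1,K]$ and
$$\hat F(M)=\max_{a\in\cA_K}\lambda(a)\big(a:M-F^*(a)\big).$$
The maximum is attained by upper semicontinuity, and $\hat F$ has the same sign as $F$. Hence solutions of $F(D^2u)=0$ are stationary solutions of $u_t=\hat F(D^2u)$. Moreover $\hat F\in\cF(\hat\cA)$, where the compact set $\hat\cA=\{\lambda(a)a:a\in\cA_K\}\subset\cA_{K^2}$ consists of matrices with equal determinants. We apply Lemma \ref{worst}.ii, and then Lemma \ref{chernoff} and Theorem \ref{bellman} with $K^2$ in place of $K$. This yields
\begin{equation}\label{lowe}
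\al(n,K)\ge\frac{\re^{n/2}}{Cn^4K^4\log^3(2K)} .
\end{equation}
The lower bounds in Theorem \ref{main} follow from \eqref{lowp} and \eqref{lowe}.

\subsection{A Rayleigh quotient}
The operator $-b:D^2+\frac y2\cdot D$ is symmetric in $L^2(\gamma_b)$ and has compact resolvent. Its Rayleigh quotient is
$$R_b(\varphi)=\frac{\int(bD\varphi\cdot D\varphi)\,\gamma_b}{\int\varphi^2\gamma_b}.$$
The homogeneity of both examples is twice a Dirichlet eigenvalue of such an operator, and one test function serves for both.

\begin{lemma}\label{test}
Let $a,b\in\cA_K$ with $\Theta(a,b)\le1/2$. The function $\varphi=(1-\gamma_a/\gamma_b)^+$, which vanishes outside $\{\gamma_b>\gamma_a\}$, satisfies $R_b(\varphi)\le16NK\,\Theta(a,b)$.
\end{lemma}

\begin{proof}
On $\{\gamma_b>\gamma_a\}$ we have $D\varphi=\frac{\gamma_a}{2\gamma_b}(a^{-1}-b^{-1})y$. Hence
$$(bD\varphi\cdot D\varphi)\,\gamma_b\le\frac K2\big(|a^{-1}y|^2+|b^{-1}y|^2\big)\min\{\gamma_a,\gamma_b\},$$
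and by \eqref{moment} the numerator is at most $4NK\Theta(a,b)$. The denominator is at least $(\int\varphi\gamma_b)^2=(1-\Theta(a,b))^2\ge1/4$.
\end{proof}

\subsection{Construction of self-similar solutions}\label{parex}
We prove that
\begin{equation}\label{upp}
\ap(n,K)\le32NK\rp^{n/2}.
\end{equation}
We may assume that the right-hand side is less than one. By Lemmas \ref{chernoff} and \ref{worst}.i, we then have $\Theta(I,KI)\le\rp^{n/2}\le1/2$.

Let $\mu^-(R)$ be the minimum of $R_I$ over radial functions vanishing outside $B_R$, and let $\mu^+(R)$ be the minimum of $R_{KI}$ over radial functions vanishing in $B_R$. These Dirichlet eigenvalues are positive and continuous in $R$. The first decreases from $+\infty$ to $0$ and the second increases. Hence they take a common value $\mu$ at some radius $R$. By monotonicity, $\mu\le\max\{\mu^-(R_0),\mu^+(R_0)\}$ for every $R_0$. We choose $R_0$ so that $B_{R_0}=\{\gamma_I>\gamma_{KI}\}$ and apply Lemma \ref{test} to the pair $I,KI$ in both orders. This shows that
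$$\kappa=2\mu\le32NK\rp^{n/2}<1 .$$

Each of the two eigenfunctions has one sign and a nonzero derivative at $|y|=R$. Suitable multiples of them therefore glue to a $C^1$ profile $\Phi$, with $\Phi(0)=-1$, which is negative in $B_R$ and positive outside $\overline B_R$. In the variable $\eta=|y|^2/(4K)$, the exterior eigenfunction solves Kummer's equation
$$\eta\Phi''+(n/2-\eta)\Phi'+\mu\Phi=0 .$$
For $0<\mu<1$, this equation has one solution asymptotic to $\eta^\mu$ at infinity and another asymptotic to $e^\eta\eta^{-\mu-n/2}$ \cite[\S13.7]{NIST}. The second is not in $L^2(\gamma_{KI})$. Thus $\Phi(y)=O(|y|^\kappa)$, and
$$w(x,t)=(-t)^{\kappa/2}\,\Phi\big(x/\sqrt{-t}\big)$$
is bounded in $Q_1$. It is $C^1$ for $t<0$, and it solves $w_t=\Delta w$ where $w<0$ and $w_t=K\Delta w$ where $w>0$. Consequently $\beta(w)_t=\Delta w$ in the sense of distributions, where $\beta(w)=\min\{w,w/K\}$.

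Let $u_0$ be a radial $C^2$ solution of $\Delta u_0=\beta(w(\cdot,-1))$, and set
$$u(x,t)=u_0(x)+\int_{-1}^tw(x,s)\,ds .$$
Then $u$ is bounded in $Q_1$, $u_t=w$, and $\Delta u=\beta(w)$. The last function is locally Lipschitz, so $u$ is a classical solution of \eqref{cs}. Since $\Delta u(0,t)=-(-t)^{\kappa/2}$, the Hessian is not in $C^\alpha(Q_{1/2})$ for any $\alpha>\kappa$. This proves \eqref{upp}.

\subsection{Construction of homogeneous solutions}\label{ellex}
Let $k=\lfloor n/2\rfloor$. We prove that
\begin{equation}\label{upe}
\al(n,K)\le32NK\re^{k}.
\end{equation}
Again we may assume that the right-hand side is less than one, which forces $k\ge2$. We work in $\Rz^k\times\Rz^k$, and add a dummy variable if $n$ is odd. Let $a=\operatorname{diag}(KI_k,I_k)$ and $b=\operatorname{diag}(I_k,KI_k)$. Formula \eqref{formula} with $s=1/2$ gives $\Theta(a,b)\le\re^k\le1/2$. The set $\{\gamma_b>\gamma_a\}$ is the connected cone $\mathcal C=\{|x'|<|x''|\}$.

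Let $q$ be the positive homogeneous solution of $b:D^2q=0$ in $\mathcal C$ which vanishes on $\partial\mathcal C$, and let $\kappa>0$ be its degree. It is obtained, after a linear change of variables, from the first Dirichlet eigenfunction of a spherical domain, and it depends only on $|x'|$ and $|x''|$. By Euler's identity,
$$-b:D^2q+\frac x2\cdot Dq=\frac\kappa2\,q\qquad\text{in }\mathcal C.$$
Since $q$ is positive, $\kappa/2$ is the lowest Dirichlet eigenvalue of this operator in $L^2(\mathcal C,\gamma_b)$. Lemma \ref{test} yields $\kappa\le32NK\re^k<1$.

Extend $q$ by zero and set $\tilde q(x',x'')=q(x'',x')$. The distributions $b:D^2q$ and $a:D^2\tilde q$ are $O(k)\times O(k)$-invariant measures on $\{|x'|=|x''|\}$. Swapping $x'$ and $x''$ exchanges these measures and preserves every orbit in that set. Hence they coincide.

We now lift $q$ as in \cite{FR}. Since $2+\kappa$ is not an integer, the equation $a:D^2u=-q$ has a $(2+\kappa)$-homogeneous solution $u\in C^{2,\kappa}_{\rm loc}$. The function $b:D^2u+\tilde q$ is annihilated by $a:D^2$ and is homogeneous of degree $\kappa\in(0,1)$, so it vanishes. Therefore
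$$\max\{a:D^2u,\ b:D^2u\}=-\min\{q,\tilde q\}=0,$$
which is \eqref{fr}. As $q$ is not $C^\alpha$ at the origin for $\alpha>\kappa$, we obtain \eqref{upe}.

Since $\re^{-1/2}\le K^{1/4}$, the bounds \eqref{upp} and \eqref{upe} imply the upper bounds in Theorem \ref{main}, together with assertion iii). Corollary \ref{cor} follows because $\rp\sim e\log K/K$ and $\re\sim2/\sqrt K$ as $K\to\infty$. \qed

\subsection{The examples of Caffarelli \& Stefanelli and of Fern\'andez-Real}\label{remarks}
For $K=2$, and after a rescaling of time, the function $w$ of Subsection \ref{parex} is the solution in \cite{CS} which is negative at the origin and changes sign once. The matching of an interior with an exterior eigenvalue is their construction. They call its homogeneity $\alpha_1^-$ and prove that $0<\alpha_1^-<2$. Our bounds show that
$$\alpha_1^-=n^{O(1)}\Big(\frac{e\log2}{2}\Big)^{n/2}\qquad\text{as } n\to\infty,$$
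and that no convex equation with ellipticity ratio $2$ has a solution whose exponent is smaller by more than a fixed power of $n$. Likewise, Subsection \ref{ellex} is the construction which {\sc Fern\'andez-Real} \cite{FR} carries out in $\Rz^2\times\Rz^2$. What is new is the estimate of these homogeneities by Gaussian overlaps and, above all, the matching lower bound for all convex equations.

We have not closed the polynomial gap. For fixed $n$, the bounds \eqref{lowp} and \eqref{upp} place $\ap$ between $K^{-n/2-2-o(1)}$ and $K^{-n/2+1+o(1)}$, and we do not know the exact power. In particular, our results do not decide whether $\al(3,K)$ stays bounded away from zero as $K\to\infty$.

\end{document}
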